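\documentclass[12pt]{article}
\usepackage{geometry,amssymb,amsthm,amsmath,times}

\def\C{{\mathfrak C}}
\def\I{{\cal I}}
\def\tp{{\rm tp}}
\def\acl{{\rm acl}}
\def\dcl{{\rm dcl}}
\def\bdd{{\rm bdd}}
\def\pcl{{\rm pcl}}
\def\rk{{\rm rk}}
\def\eq{{\rm eq}}
\def\Aut{{\rm Aut}}
\def\ind{\mathrel{\downarrow}}
\def\phi{\varphi}
\def\bbar{\overline{b}}
\def\dbar{\overline{d}}
\def\ubar{\overline{u}}
\def\wbar{\overline{w}}
\def\xbar{\overline{x}}
\def\ybar{\overline{y}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem{Data}[Theorem]{Data}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title{Kueker's conjecture for simple and superrosy theories}
\author{Claude}
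\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kueker conjectured that a countable, complete theory whose uncountable models are all $\omega$-saturated is categorical in $\aleph_0$ or in $\aleph_1$. We prove this for simple theories. We also prove it whenever a first-order version of the Baldwin--Laskowski--Shelah rank is ordinal valued on imaginaries, and hence for all superrosy theories.
\end{abstract}

If a countable, complete theory is categorical in $\aleph_0$ or in $\aleph_1$, then each of its uncountable models is $\omega$-saturated. Kueker conjectured the converse. Hrushovski \cite{Hr89} proved it for stable theories, and Shami \cite{Shami} took the first steps for simple theories. In this paper we settle the simple case. We also settle the superrosy case, which includes theories with the strict order property.

To prove the conjecture for a theory one must build an uncountable model that omits a type. Baldwin, Laskowski and Shelah \cite{BLS16,BLS25} faced a similar task in their study of atomic classes, and we adapt their tools, none of which requires stability. The first is {\em pseudo-closure}, the set of elements that no elementary submodel can avoid. The second is the rank of \cite{BLS25}, which drops when a new element of the closure of a tuple is added to the base. The third is the construction of uncountable models from complete formulas in which a leading variable is kept outside the closure of the earlier levels.

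In a counterexample to the conjecture, pseudo-closure is as large as it can be, and this yields definable sets that are rich in algebraic points. The rank lets us choose such a set on which algebraic closure has exchange. The main new step is to show that this set has Morley rank one. For that we run the construction by levels, requiring that the leading variables have types that are isolated among the independent types. A second use of the rank shows that the resulting strongly minimal set controls the whole structure. In a simple theory the rank need not be ordinal valued, and forking and canonical bases take its place.

We do not prove the conjecture for arbitrary theories. Our results show that a counterexample is not simple and has a type of infinite rank in $T^{\eq}$.

The rank is defined in Section~2, where Theorem~\ref{summary} lists the results. Section~3 develops the general tools, Section~4 produces the strongly minimal set, and Section~5 treats ranked theories and simple theories in turn.

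\section{Context}

Buechler \cite{Bu} proved the conjecture for superstable theories. Hrushovski \cite{Hr89} proved it for stable theories, for theories that interpret an infinite linear order, and for theories with Skolem functions. Tanovi\'c \cite{Tan} showed that a counterexample in which $\dcl(\emptyset)$ is infinite cannot have the strict order property. Shami \cite{Shami} showed that a simple counterexample eliminates $\exists^\infty$ and interprets weakly minimal formulas. To our knowledge, the conjecture has remained open even for unstable supersimple theories.

Several ingredients below are known, and we include proofs of the forms that we need. The minimality of prime models and the use of almost minimal formulas (Lemma~\ref{minimal} and Proposition~\ref{anchor}) go back to \cite{Hr89}. Proposition~\ref{shami} is essentially Shami's theorem. Co-analyzability is taken from \cite{HHM}. The averaging argument in Theorem~\ref{rankone} is an easy case of a theorem in \cite{BPP}. Lemma~\ref{foreign} follows the standard passage from non-orthogonality to internality \cite{Wag}, and we use it as in Hrushovski's analysis of unidimensional theories \cite{Hr90}. One step of our rank is an instance of Adler's $M$-dividing \cite{Ad}.

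\section{The rank and statements of the main results}

Throughout, $T$ is a complete theory in a countable language with infinite models, and $\C$ is its monster model. Models are small elementary submodels of $\C$, tuples are finite, and `definable' allows parameters. The set defined by $\phi(x,b)$ is written $\phi(\C,b)$. We say that $T$ {\em eliminates $\exists^\infty$} if, for each formula $\phi(x,z)$, the finite sets $\phi(\C,b)$ have bounded size.

\begin{Definition}
$T$ is a {\em Kueker theory} if every uncountable model of $T$ is $\omega$-saturated and $T$ is not $\aleph_0$-categorical.
\end{Definition}

The conjecture says that Kueker theories are $\aleph_1$-categorical. The following is the rank of \cite{BLS25}, with algebraic closure in place of pseudo-closure and without the clause that quantifies over types of new parameters.

\begin{Definition}
For tuples $d$ and $a$, we always have $\rk(d/a)\ge0$. For $\alpha>0$, put $\rk(d/a)\ge\alpha$ if for every $\beta<\alpha$ there are a tuple $b$ and an element $c$ such that
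\begin{enumerate}
\item $c\in\acl(abd)\setminus\acl(ab)$; and
\item $\rk(d/abc)\ge\beta$.
\end{enumerate}
Write $\rk(d/a)=\infty$ if this holds for every $\alpha$. Call $T$ {\em ranked} if $\rk(d/a)<\infty$ for all $d$ and $a$. The same definition, with imaginaries allowed, says what it means for $T^{\eq}$ to be ranked.
\end{Definition}

\begin{Example}
If $\acl$ has exchange, then each step lowers the dimension of $d$, so $\rk(d/a)$ is at most the length of $d$. By contrast, let $d\neq0,1$ in an atomless Boolean algebra, and take disjoint elements $e_n$, each meeting both $d$ and its complement. The elements $d\wedge e_n$ show that $\rk(d/\emptyset)=\infty$. This theory is $\aleph_0$-categorical, so infinite rank does not by itself yield a model that fails to be $\omega$-saturated.
\end{Example}

\begin{Theorem}\label{summary}
A Kueker theory $T$ is $\aleph_1$-categorical in each of the following cases.
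\begin{enumerate}
\item (Theorem~\ref{simple}) $T$ is simple.
\item (Theorem~\ref{ranked}) $T^{\eq}$ is ranked. This holds if $T$ is superrosy.
\item (Theorem~\ref{ranked}) $T$ is ranked and eliminates $\exists^\infty$. This holds if $T$ is geometric, that is, if $\acl$ has exchange and $\exists^\infty$ is eliminated.
\end{enumerate}
\end{Theorem}

Since $\aleph_1$-categorical theories are superrosy, the full conjecture is equivalent to the statement that $T^{\eq}$ is ranked for every Kueker theory $T$.

Naming a tuple $a$ preserves the hypotheses of Theorem~\ref{summary}. Also, every uncountable model of a Kueker theory realizes $\tp(a)$, so $T$ is $\aleph_1$-categorical if the expansion is. We therefore name tuples whenever convenient.

\section{Properties of the rank, pseudo-closure, and small sets}

We start with the formal properties of the rank. Clause (3) parallels the characterization of infinite rank by chains in \cite{BLS25}.

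\begin{Lemma}\label{basic}
\begin{enumerate}
\item $\rk(d/ab)\le\rk(d/a)$.
\item If $\rk(d/a)<\infty$ and $c\in\acl(abd)\setminus\acl(ab)$, then $\rk(d/abc)<\rk(d/a)$.
\item $\rk(d/a)=\infty$ if and only if there are finite sets $a\subseteq a_0\subseteq a_1\subseteq\cdots$ and elements $c_n\in a_{n+1}$ with $c_n\in\acl(a_nd)\setminus\acl(a_n)$.
\item If $T$ is superrosy, then $T^{\eq}$ is ranked. If $T^{\eq}$ is ranked, then so is $T$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) and (2) are immediate. For (3), the ordinal values of $\rk$ form a set. So if $\rk(d/a)=\infty$, then $b$ and $c$ in the definition can be chosen with $\rk(d/abc)=\infty$, and we iterate. Conversely, given a chain, induction on $\alpha$ shows that $\rk(d/a_n)\ge\alpha$ for all $n$.

For (4), in a chain as in (3) each $\tp(d/a_{n+1})$ thorn-forks over $a_n$, and a superrosy theory has no infinite thorn-forking chain \cite{On}. Finally, a chain in $T$ is a chain in $T^{\eq}$.
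\end{proof}

\medskip
{\bf For the rest of the paper, $T$ is a Kueker theory.}

\subsection{Pseudo-closure and anchored sets}

\begin{Lemma}\label{minimal}
$T$ is small. Hence over each tuple $a$ there is a countable atomic model $M(a)$. No proper elementary submodel of $M(a)$ contains $a$; in the notation of \cite{BLS16}, $\pcl(a)=M(a)$.
\end{Lemma}

\begin{proof}
An Ehrenfeucht--Mostowski model of size $\aleph_1$ realizes only countably many types over $\emptyset$, and it is $\omega$-saturated. So $T$ is small.

If $M(a)$ had a proper elementary submodel containing $a$, then Vaught's chain argument would give an uncountable model atomic over $a$. As $T$ is not $\aleph_0$-categorical, there is a non-isolated type over $a$, and that model would omit it.
\end{proof}

\begin{Definition}
An infinite $a$-definable set $D$ is {\em anchored over $a$} if every non-empty $a$-definable subset of $D$ meets $\acl(a)$. Equivalently, $D(M(a))\subseteq\acl(a)$. It is {\em almost minimal over $a$} if, in addition, it contains exactly one non-algebraic type over $a$.
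\end{Definition}

The next result converts pseudo-closure into algebraic closure.

\begin{Proposition}\label{anchor}
If $X$ is infinite and $a$-definable, then some subset of $X$ is almost minimal over a tuple containing $a$.
\end{Proposition}

\begin{proof}
We first find an anchored subset. Put $M=M(a)$. We may assume that some $d\in X(M)$ is not in $\acl(a)$. There are a tuple $b\supseteq a$ in $M$ with $d\notin\acl(b)$ and a consistent formula $\psi(w,b)$ such that
$$d\in\acl(bw)\quad\hbox{for every } w\in\psi(M,b).$$
For otherwise we could add witnesses to $a$ one at a time, keeping $d$ non-algebraic, and obtain an elementary submodel of $M$ that omits $d$.

Let $D\subseteq X$ be the infinite set of realizations of the isolated type $\tp(d/b)$, and fix $w\in\psi(M,b)$. Each $d'\in D(M)$ is conjugate to $d$ under $\Aut(M/b)$, so $d'\in\acl(bw)$. Every non-empty $bw$-definable subset of $D$ meets $M$, so $D$ is anchored over $bw$.

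Now the non-algebraic types in an anchored set form a non-empty countable compact space. Restricting to a formula that isolates a point of this space gives an almost minimal set.
\end{proof}

The next Proposition says that no infinite definable set can be kept fixed while a model grows indefinitely.

\begin{Proposition}\label{grow}
Let $X$ be infinite and $a$-definable. There is a countable model $M\supseteq a$ such that, for every element $y\notin M$, some non-empty $My$-definable subset of $X$ is disjoint from $M$.
\end{Proposition}

\begin{proof}
Suppose not. Given a countable model $M\supseteq a$, choose $y\notin M$ such that every non-empty $My$-definable subset of $X$ meets $M$. The partial type
$$\{x\in X\}\cup\{x\neq d:d\in X(M)\}$$
is then non-isolated over $My$. By the Omitting Types Theorem, $M$ has a proper countable elementary extension $M'$ with $X(M')=X(M)$.

Choose $D\subseteq X$ anchored over some $a'\supseteq a$. Starting from $M(a')$ and iterating $\omega_1$ times, we obtain an uncountable model $N$ with $D(N)\subseteq\acl(a')$. It omits the non-algebraic types in $D$ over $a'$, so it is not $\omega$-saturated.
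\end{proof}

\subsection{Small sets}

\begin{Definition}
An {\em ideal} is a collection $\I$ of definable sets, in any of the sorts under consideration, that contains the finite sets and is closed under finite unions and definable subsets. An element is {\em small over $A$} if it lies in an $A$-definable member of $\I$. The ideal is {\em transitive over} a tuple $b$ if, whenever $b\subseteq A$, $c$ is small over $A$, and $y$ is small over $Ac$, then $y$ is small over $A$.
\end{Definition}

The following holds both for $T$ and for $T^{\eq}$. The rank, the ideal and $\acl$ are all to be read in the same one of these.

\begin{Proposition}\label{least}
Suppose the theory is ranked, $\I$ is transitive over $b$, and the home sort is not in $\I$. There is a tuple $a\supseteq b$ such that, for every countable model $M\supseteq a$, there is $y\notin M$ in the home sort for which no element of $\acl(My)\setminus M$ is small over $M$.
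\end{Proposition}

\begin{proof}
By compactness, some element of the home sort is not small over $b$. Choose $a\supseteq b$ and $y$ in the home sort, not small over $a$, with $\rk(y/a)$ as small as possible. Fix $M\supseteq a$. No formula in $\tp(y/a)$ is covered by finitely many members of $\I$. So, after replacing $y$ by a conjugate over $a$, we may assume that $y$ is not small over $M$. In particular $y\notin M$.

Suppose that $c\in\acl(My)\setminus M$ is small over $M$. Choose a tuple $m$ from $M$ such that $c\in\acl(amy)$ and $c$ is small over $am$. By Lemma~\ref{basic}(2), $\rk(y/amc)<\rk(y/a)$, so $y$ is small over $amc$. By transitivity $y$ is small over $am$, a contradiction.
\end{proof}

Our main example of an ideal comes from a strongly minimal set. For the rest of this section, let $K$ be a $\emptyset$-definable strongly minimal subset of the home sort.

\begin{Definition}
A definable set $X$, possibly of imaginaries, has {\em depth at most $0$} if it is finite. It has {\em depth at most $n+1$} if $X\subseteq\bigcup_{d\in K}X_d$ for some definable family of sets $X_d$ of depth at most $n$. It is {\em co-analyzable} if it has finite depth. An element is {\em co-analyzable over $A$} if it lies in an $A$-definable co-analyzable set.
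\end{Definition}

\begin{Lemma}\label{coan}
\begin{enumerate}
\item If $\phi(\C,b)$ has depth at most $n$, then so does $\phi(\C,b')$ for all $b'$ satisfying some formula in $\tp(b)$. If $n>0$, a covering family can be defined over any model containing $b$.
\item The co-analyzable sets form an ideal that is transitive over $\emptyset$.
\item Co-analyzable sets have ordinal Morley rank.
\item If $M\preceq N$ and $K(M)=K(N)$, then $X(M)=X(N)$ for every $M$-definable co-analyzable set $X$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) The case $n=0$ is clear. Suppose $\phi(\C,b)$ is covered by sets $\theta(\C,d,e)$ of depth at most $n$, for $d\in K$. By induction and compactness there is a formula $\delta(v,w)$ that holds of $(d,e)$ for all $d\in K$, and such that $\delta(d',e')$ implies that $\theta(\C,d',e')$ has depth at most $n$. The required formula in $\tp(b)$ says that, for some $w$, we have $\delta(v,w)$ for all $v\in K$ and the sets $\theta(\C,v,w)$ cover $\phi(\C,z)$. A witness $w$ exists in any model containing $b$.

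(2) Closure under subsets and finite unions is clear. By (1) and compactness, the depths in a definable family of co-analyzable sets are bounded.

We claim that the union of such a family $(X_c)_{c\in Y}$ is co-analyzable whenever $Y$ is. Argue by induction on the depth of $Y$. If $Y$ is covered by sets $Y_d$ of smaller depth, then the sets $\bigcup\{X_c:c\in Y\cap Y_d\}$ are co-analyzable. They form a definable family, so they have bounded depth, and the claim follows.

Now suppose $c$ lies in an $A$-definable co-analyzable set $Y$, and $y$ lies in a co-analyzable set $X_c$ defined over $Ac$. By (1), we may shrink $Y$ over $A$ so that $X_{c'}$ is co-analyzable for every $c'\in Y$. The union of these sets is $A$-definable and contains $y$.

(3) It suffices to show that $X$ has countably many types over each countable model $M$ over which it is defined. Take a covering family over $M$. There are countably many types of elements $d\in K$ over $M$. For each of them, induction gives countably many types in $X_d$ over $Md$.

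(4) Take a covering family over $M$. Each element of $X(N)$ lies in $X_d$ for some $d\in K(N)=K(M)$, and induction applies.
\end{proof}

\begin{Corollary}\label{cat}
If the home sort is co-analyzable, then $T$ is $\aleph_1$-categorical.
\end{Corollary}

\begin{proof}
By Lemma~\ref{coan}(3), $T$ is $\omega$-stable. Let $N$ have size $\aleph_1$. By Lemma~\ref{coan}(4), no proper elementary submodel of $N$ contains $K(N)$. So $K(N)$ has size $\aleph_1$, and $N$ is prime over a basis of $K(N)$. Any two such bases have the same type, so $N$ is unique up to isomorphism.
\end{proof}

\begin{Corollary}\label{growK}
For every tuple $a$ there is a countable model $M\supseteq a$ such that $K\cap\acl(My)\not\subseteq M$ for every element $y\notin M$.
\end{Corollary}

\begin{proof}
Apply Proposition~\ref{grow} to $K$. A definable subset of $K$ that misses the infinite set $K(M)$ is finite.
\end{proof}

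\section{Anchored sets with exchange have Morley rank one}

This section uses neither the rank nor simplicity. We work with the following Data, which Section~5 will supply.

\begin{Data}\label{data}
$T$ eliminates $\exists^\infty$, and $D$ is a subset of the home sort that is anchored over $\emptyset$. The restriction of $\acl$ to $D$ has exchange. We put $C=D\cap\acl(\emptyset)$.
\end{Data}

Independence of tuples from $D$ refers to this pregeometry. For a tuple $\ubar$ of variables ranging over $D$, write $\exists^\infty\ubar$ for $\exists^\infty u_1\cdots\exists^\infty u_n$. This quantifier is first-order. For $\bbar$ from $D$, the formula $\exists^\infty\ubar\,\phi(\ubar,\bbar)$ holds exactly when $\phi(\ubar,\bbar)$ has a solution that is independent over $\bbar$.

\subsection{Generic tuples}

\begin{Definition}
Let $\Sigma_n\subseteq S_n(\emptyset)$ be the closed set of types of independent $n$-tuples from $D$. An independent $n$-tuple is {\em generic} if its type is an isolated point of $\Sigma_n$. The empty tuple is generic.
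\end{Definition}

Since $T$ is small, the isolated points of $\Sigma_n$ are dense. So every formula satisfied by an independent tuple is satisfied by a generic one.

\begin{Lemma}\label{generic}
Suppose $\xbar$ is generic and $\tp(m/\xbar)$ is isolated.
\begin{enumerate}
\item Every infinite $\xbar m$-definable subset of $D$ meets $C$.
\item If $y\in D$ and $\tp(y/\xbar)$ is isolated, then $y\in\acl(\xbar)$. In particular, $D\cap\acl(\xbar m)\subseteq\acl(\xbar)$.
\item Every independent tuple from $D\cap\acl(\xbar)$ is generic.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\chi(\ubar)$ isolate $\tp(\xbar)$ in $\Sigma_n$, and let $\psi(z,\xbar)$ isolate $\tp(m/\xbar)$.

(1) Let $\phi(v,m,\xbar)$ define an infinite subset of $D$, and choose a solution $y\notin\acl(\xbar m)$. By exchange, $\xbar$ is independent over $y$. So $y$ satisfies
$$\exists^\infty\ubar\,\exists z\,\bigl(\chi(\ubar)\wedge\psi(z,\ubar)\wedge\phi(v,z,\ubar)\bigr).$$
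This formula has no parameters and $D$ is anchored, so it has a solution $c\in C$. Take witnesses $\xbar'$ and $m'$ for $c$, with $\xbar'$ independent. By the choice of $\chi$ and $\psi$, some automorphism maps $\xbar'm'$ to $\xbar m$. It maps $c$ to an element of $C$ that satisfies $\phi(v,m,\xbar)$.

(2) If $\tp(y/\xbar)$ were isolated and non-algebraic, then its realizations would form an infinite definable set missing $C$, contrary to (1). For the second statement, an element of $\acl(\xbar m)$ has an isolated type over $\xbar$.

(3) Let $\ybar$ be such a tuple. Choose a subtuple $\xbar_1$ of $\xbar$ such that $\ybar\xbar_1$ is a basis of $D\cap\acl(\xbar)$. Split the variables $\ubar$ correspondingly into $\ubar_1$ and $\ubar_2$. Let $\alpha(\ybar,\xbar)$ isolate $\tp(\ybar/\xbar)$, and arrange that $\alpha$ has finitely many solutions for every value of $\ubar$. Then $\ybar$ satisfies
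$$\exists^\infty\ubar_1\,\exists\ubar_2\,\bigl(\chi(\ubar)\wedge\alpha(\ybar,\ubar)\bigr),$$
where all the variables range over $D$.

Suppose an independent tuple $\ybar'$ also satisfies this formula. Take a witness $\xbar'$ with $\xbar_1'$ independent over $\ybar'$. Then $\ybar'\xbar'_1$ is an independent $n$-tuple in $\acl(\xbar')$, so $\xbar'$ is independent. Hence $\tp(\xbar')=\tp(\xbar)$, and $\alpha$ gives $\tp(\ybar')=\tp(\ybar)$.
\end{proof}

\subsection{The conditions}

Call a model $M$ {\em good} if every tuple from $M$ has an isolated type over some generic tuple from $M$. The prime model is good, and so is the union of a chain of good models. The next Proposition adds one level. As in the striated conditions of \cite{BLS16,BLS25}, the level has one leading variable that is kept non-algebraic, and all the other variables are witnesses.

\begin{Proposition}\label{level}
Every countable good model $M$ has a proper countable good elementary extension.
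\end{Proposition}

\begin{proof}
Add new constants $x,w_0,w_1,\dots$. A {\em condition} is a formula $\phi(x,\wbar,m)$, with $m$ from $M$, such that $\exists\wbar\,\phi$ defines an infinite subset of $D$ when $x$ is read as a variable. A condition {\em extends} another if it implies it modulo the elementary diagram of $M$. We show that any condition $\phi$ can be extended to meet each of the following requirements.

\medskip\noindent{\bf A. Completeness.} Decide a given sentence $\sigma$. One of $\phi\wedge\sigma$ and $\phi\wedge\neg\sigma$ is a condition.

\medskip\noindent{\bf B. Henkin.} Provide a witness for a given formula $\theta(v)$. If $w_j$ is fresh, then $\phi\wedge(\exists v\,\theta(v)\rightarrow\theta(w_j))$ is a condition.

\medskip\noindent{\bf C. Properness.} Make $x$ different from a given $d\in M$. The formula $\phi\wedge x\neq d$ is a condition.

\medskip\noindent{\bf D. Isolation.} Make a given tuple of the $w_j$ isolated over a generic tuple.

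Write the condition as $\phi(x,\wbar,m)$, where $\wbar$ includes the given tuple. Since $M$ is good, there are a generic $n$-tuple $\xbar$ from $M$ and a formula $\psi(z,\xbar)$ isolating $\tp(m/\xbar)$. Let $\chi$ isolate $\tp(\xbar)$ in $\Sigma_n$. As $\phi$ is a condition, the formula
$$\chi(\ubar)\wedge\exists z\,\exists\wbar\,\bigl(\psi(z,\ubar)\wedge\phi(v,\wbar,z)\bigr)$$
is satisfied by an independent tuple, and therefore by a generic one. The first $n$ coordinates of that tuple have the type of $\xbar$, so we may take it to be $\xbar x^*$.

By smallness, choose witnesses $m^*,\wbar^*$ whose type over $\xbar x^*$ is isolated. Since $\psi(m^*,\xbar)$ holds, we may apply an automorphism fixing $\xbar$ and assume that $m^*=m$. Let $\chi'$ isolate $\tp(\xbar x^*)$ in $\Sigma_{n+1}$, and let $\psi'(z,\wbar,\xbar,x^*)$ isolate $\tp(m\wbar^*/\xbar x^*)$. Put
$$\phi'\;=\;\phi(x,\wbar,m)\wedge\chi'(\xbar,x)\wedge\psi'(m,\wbar,\xbar,x).$$
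We have $x^*\notin\acl(\xbar)$, so $x^*\notin\acl(\xbar m)$ by Lemma~\ref{generic}(2). Since $x^*$ satisfies $\exists\wbar\,\phi'$, it follows that $\phi'$ is a condition. This is the required extension.

\medskip
There are countably many requirements. A sequence of conditions meeting all of them determines a countable model $M'\succeq M$ in which every element is named by some $w_j$, and in which $x\notin M$. In requirement D, the tuple $\xbar x$ is then independent and satisfies $\chi'$, so it has the type of $\xbar x^*$. Thus $\xbar x$ is generic, and $\psi'$ shows that $\tp(\wbar/\xbar x)$ is isolated. So $M'$ is good.
\end{proof}

\begin{Corollary}\label{meets}
\begin{enumerate}
\item Every infinite definable subset of $D$ meets $C$.
\item Each $\Sigma_n$ is finite.
\end{enumerate}
\end{Corollary}

\begin{proof}
Iterating Proposition~\ref{level} gives an uncountable good model. It is $\omega$-saturated, so {\em every} tuple of $\C$ has an isolated type over some generic tuple. Now (1) follows from Lemma~\ref{generic}(1). By parts (2) and (3) of that Lemma, every independent tuple is generic. So the compact space $\Sigma_n$ is discrete.
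\end{proof}

\subsection{Computing the Morley rank}

\begin{Theorem}\label{rankone}
Given Data~\ref{data}, the set $D$ has Morley rank one. In particular, it has a strongly minimal subset.
\end{Theorem}

\begin{proof}
Fix a formula $\phi(v,z)$ that implies $v\in D$. Write $b\sim b'$ if $\phi(\C,b)$ and $\phi(\C,b')$ have finite symmetric difference. By elimination of $\exists^\infty$, the relation $\sim$ is $\emptyset$-definable, and these finite differences have size at most some $k$.

If $b\not\sim b'$, then the two sets differ at a point of $C$, by Corollary~\ref{meets}(1). By compactness, this point can always be taken in a fixed finite subset of $C$. So $\sim$ has finitely many classes, and each is represented in the prime model $M_0$.

We claim that each $\phi(\C,b)$ differs by a finite set from a set definable over $\acl^{\eq}(\emptyset)$. We may assume that $b$ is from $M_0$. Put $X=\phi(M_0,b)$, which is a subset of $C$. Let $G$ be the stabilizer in $\Aut(M_0)$ of the class of $b$. Then $G$ has finite index, its orbits on $C$ are finite, and $|X\triangle gX|\le k$ for all $g\in G$.

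Suppose that $2k+1$ of these orbits meet both $X$ and its complement. The group $G$ acts on their union through a finite group. For each such orbit $O$, the stabilizer of $X\cap O$ is a proper subgroup, so at least half of the finite group moves $X\cap O$. By averaging, a single $g$ moves $X\cap O$ for at least $k+1$ orbits $O$. This contradicts $|X\triangle gX|\le k$.

So a finite modification of $X$ is $G$-invariant. It is definable over $M_0$, and its canonical parameter has a finite orbit under $\Aut(M_0)$. As $M_0$ is atomic and homogeneous, that parameter is algebraic. This proves the claim.

Now suppose that $D$ has infinitely many disjoint infinite definable subsets. By the claim, there are $\emptyset$-definable equivalence relations $E_0\supseteq E_1\supseteq\cdots$ on $D$, each with finitely many classes, such that $E_{n+1}$ has more infinite classes than $E_n$. For each $n$, some $E_n$-class contains two infinite $E_{n+1}$-classes. Choose an independent pair with one coordinate in each. These pairs have distinct types for distinct $n$, contrary to the finiteness of $\Sigma_2$.
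\end{proof}

\section{Ranked theories and simple theories are categorical}

In each case we eliminate $\exists^\infty$, find an anchored set with exchange, and show that the home sort is co-analyzable. The first step begins in the same way in both cases.

\begin{Lemma}\label{pseudofinite}
If $T$ does not eliminate $\exists^\infty$, then there is an infinite set $X=\phi(\C,b)$ such that:
\begin{enumerate}
\item every formula in $\tp(b)$ is satisfied by some $b'$ with $\phi(\C,b')$ finite; and
\item for every tuple $a\supseteq b$ there is a countable model $M\supseteq a$ such that, for every element $y\notin M$, some $My$-definable subset of $X$ has its canonical parameter outside $M^{\eq}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\tp(b)$ be a limit of types $\tp(b_n)$, where the sets $\phi(\C,b_n)$ are finite and their sizes tend to infinity. This gives (1). Clause (2) follows from Proposition~\ref{grow}, because a non-empty $M$-definable set meets $M$.
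\end{proof}

\subsection{Ranked theories}

\begin{Proposition}\label{rankedinfty}
If $T^{\eq}$ is ranked, then $T$ eliminates $\exists^\infty$.
\end{Proposition}

\begin{proof}
Otherwise, take $X=\phi(\C,b)$ as in Lemma~\ref{pseudofinite}. We define an ideal $\I$ in $T^{\eq}$. Put $\psi(\C,a,b)$ into $\I$ if there is $\delta(u,z)\in\tp(a,b)$ such that
$$\psi(\C,a',b')\hbox{ is finite whenever }\delta(a',b')\hbox{ holds and }\phi(\C,b')\hbox{ is finite.}$$
If $\psi_0(\C,a_0,b)\subseteq\psi(\C,a,b)$, then the formula
$$\exists u\,\bigl(\delta(u,z)\wedge\forall x\,(\psi_0(x,u_0,z)\rightarrow\psi(x,u,z))\bigr)$$
puts the smaller set into $\I$. So membership does not depend on the defining formula, and $\I$ is closed under definable subsets. It clearly contains the finite sets and is closed under finite unions. By Lemma~\ref{pseudofinite}(1), it does not contain the home sort.

For transitivity over $b$, suppose $c\in\chi(\C,a,b)$ and $y\in\psi(\C,c,a,b)$, where these sets are put into $\I$ by $\delta_1(u,z)$ and $\delta_2(v,u,z)$, respectively. Then $y$ satisfies
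$$\exists v\,\bigl(\chi(v,a,b)\wedge\delta_2(v,a,b)\wedge\psi(x,v,a,b)\bigr).$$
A finite union of finite sets is finite, so $\delta_1$ puts this set into $\I$.

Take $a$ from Proposition~\ref{least}, then $M$ from Lemma~\ref{pseudofinite}(2), and then $y\notin M$ from Proposition~\ref{least}. Let $X\cap\theta(\C,y,m)$ be any $My$-definable subset of $X$. The canonical parameters of the sets $X\cap\theta(\C,y',m)$, as $y'$ varies, form an $M$-definable set. It belongs to $\I$, since a finite set has only finitely many subsets. So the canonical parameter of $X\cap\theta(\C,y,m)$ is small over $M$. It lies in $\acl^{\eq}(My)$, and hence in $M^{\eq}$. This contradicts the choice of $M$.
\end{proof}

\begin{Proposition}\label{rankedexchange}
If $T$ is ranked, then after naming a tuple there is an almost minimal subset of the home sort on which $\acl$ has exchange.
\end{Proposition}

\begin{proof}
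By Proposition~\ref{anchor} there are almost minimal subsets of the home sort. Choose one, say $D$ over $a$, whose non-algebraic type has the least possible rank $\rho$.

Suppose that exchange over $a$ fails. Then there are a tuple $b$ and $y,c\in D$ with $c\in\acl(aby)\setminus\acl(ab)$ and $y\notin\acl(abc)$. Choose a formula $\theta(u,v)$ over $ab$ that holds of $(c,y)$ and has finitely many solutions in $u$ for each value of $v$. The set $\{y'\in D:\theta(c,y')\}$ is infinite, so it has a subset $D'$ that is almost minimal over some $a'\supseteq abc$.

Let $y'$ realize the non-algebraic type of $D'$ over $a'$. Then $y'$ realizes the non-algebraic type of $D$ over $a$, and $c\in\acl(aby')\setminus\acl(ab)$. By Lemma~\ref{basic},
$$\rk(y'/a')\le\rk(y'/abc)<\rk(y'/a)=\rho,$$
contrary to the choice of $\rho$.
\end{proof}

\begin{Theorem}\label{ranked}
If $T^{\eq}$ is ranked, or if $T$ is ranked and eliminates $\exists^\infty$, then $T$ is $\aleph_1$-categorical.
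\end{Theorem}

\begin{proof}
By Lemma~\ref{basic}(4) and Proposition~\ref{rankedinfty}, the first hypothesis implies the second. By Proposition~\ref{rankedexchange} and Theorem~\ref{rankone}, after naming a tuple there is a $\emptyset$-definable strongly minimal subset $K$ of the home sort.

Suppose the home sort is not co-analyzable. Apply Proposition~\ref{least} in $T$ to the ideal of co-analyzable sets, which contains $K$. We obtain a tuple $a$ such that for every countable model $M\supseteq a$ there is $y\notin M$ with $K\cap\acl(My)\subseteq M$. This contradicts Corollary~\ref{growK}. So Corollary~\ref{cat} applies.
\end{proof}

\subsection{Simple theories}

Assume now that $T$ is simple. We work in $T^{\eq}$ and write $y\ind_A B$ for forking independence. Besides the basic forking calculus, for which see \cite{Wag}, we use the following results.

\begin{Fact}\label{facts}
\begin{enumerate}
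\item {\rm \cite{KP,Wag}} For each complete type $p$ over $\emptyset$, the set of pairs $(y,c)$ with $y\models p$ and $y\ind c$ is type-definable over $\emptyset$.
\item {\rm (Independence Theorem \cite{KP})} Suppose $b_1\ind_A b_2$, and $c_1,c_2$ have the same Lascar strong type $P$ over $A$, with $c_i\ind_A b_i$. Then some realization $c$ of $P$ satisfies $\tp(c_1/Ab_1)\cup\tp(c_2/Ab_2)$ and $c\ind_A b_1b_2$.
\item {\rm \cite{HKP}} The Lascar strong type of $u$ over $B$ has a canonical base, a hyperimaginary $e\in\bdd(B)$. It lies in the bounded closure of any infinite Morley sequence in that type. For $A\subseteq B$, we have $u\ind_A B$ if and only if $e\in\bdd(A)$.
\item {\rm \cite{BPW}} If $e\in\bdd(y)$, then there is a hyperimaginary $e^*$ such that an automorphism fixes $e^*$ exactly when it permutes the conjugates of $e$ over $y$.
\item {\rm \cite{Kim}} In a small theory, a hyperimaginary that is definable over a finite tuple is interdefinable with a set of imaginaries.
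\end{enumerate}
\end{Fact}

\begin{Proposition}\label{shami}
$T$ eliminates $\exists^\infty$. If $D$ is a subset of the home sort that is almost minimal over $\emptyset$, then $\acl$ has exchange on $D$.
\end{Proposition}

\begin{proof}
Suppose the first statement fails. Take $X=\phi(\C,b)$ and $M\supseteq b$ as in Lemma~\ref{pseudofinite}, and fix a non-algebraic $p\in S_1(\emptyset)$.

Let $m$ be a tuple from $M$ that begins with $b$. Given finitely many formulas $\theta_i(x,y,m)$, let $f(y,m)$ be the tuple of canonical parameters of the sets $\phi(\C,b)\cap\theta_i(\C,y,m)$. Then $f$ is a $\emptyset$-definable function. By Fact~\ref{facts}(1), the set
$$W=\{m':\hbox{there is }y\models p\hbox{ with }y\ind m'f(y,m')\}$$
is type-definable over $\emptyset$. If $m'$ begins with $b'$ and $\phi(\C,b')$ is finite, then $f(y,m')\in\acl(m')$ for every $y$, so $m'\in W$. By Lemma~\ref{pseudofinite}(1), $\tp(m)$ is a limit of the types of such $m'$. Hence $m\in W$.

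By compactness there is $y\models p$ with $y\ind ME$, where $E$ is the set of canonical parameters of all $My$-definable subsets of $X$. Then $y\notin M$. Since $E\subseteq\dcl(My)$ and $y\ind_M E$, we have $E\subseteq M$. This contradicts the choice of $M$.

For the second statement, let $p$ be the non-algebraic type of $D$, and let $\psi(\C,c)$ be an infinite subset of $D$. The set $W'$ of those $c'$ for which $\psi(\C,c')$ contains some $y\models p$ with $y\ind c'$ is type-definable over $\emptyset$.

Suppose $c'$ is from the prime model and $\psi(\C,c')$ is an infinite subset of $D$. Then $\psi(\C,c')$ has infinitely many points in $\acl(\emptyset)$. So it belongs to a non-algebraic type over $c'$ that is finitely satisfiable in $\acl(\emptyset)$. Such a type extends $p$ and does not fork over $\emptyset$, so $c'\in W'$. By elimination of $\exists^\infty$, $\tp(c)$ is a limit of the types of such $c'$. Hence $c\in W'$.

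Thus no infinite definable subset of $D$ forks over $\emptyset$. It follows that $y\ind B$ whenever $y\in D\setminus\acl(B)$, and exchange follows from the symmetry of forking.
\end{proof}

By Propositions~\ref{anchor} and~\ref{shami} and Theorem~\ref{rankone}, we may name a tuple and fix a $\emptyset$-definable strongly minimal subset $K$ of the home sort. The next two Lemmas replace Proposition~\ref{least}.

\begin{Lemma}\label{descend}
If $c$ is co-analyzable over $AB$ and $c\ind_A B$, then $c$ is co-analyzable over $A$.
\end{Lemma}

\begin{proof}
Let $P$ be the Lascar strong type of $c$ over $A$. Consider the co-analyzable sets $\phi(\C,b)$ that contain a realization of $P$ independent from $b$ over $A$. There is at least one. By Lemma~\ref{coan}(3), we may choose one of least Morley rank, and then of least Morley degree. Let $(b_i:i<\omega_1)$ be a Morley sequence over $A$ in the Lascar strong type of $b$, and put $X_i=\phi(\C,b_i)$. Each $X_i$ contains a realization of $P$ independent from $b_i$ over $A$.

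Fix $i\neq j$. By the Independence Theorem, $X_i\cap X_j$ contains a realization of $P$ independent from $b_ib_j$ over $A$. By minimality it has the same rank and degree as $X_i$, so $X_i\setminus X_j$ has smaller rank.

Now suppose that $c'$ realizes $P$ and $c'\ind_A b_j$. If $c'\notin X_j$, then the Independence Theorem gives a realization of $P$ in $X_i\setminus X_j$ that is independent from $b_ib_j$ over $A$. This contradicts minimality, so $c'\in X_j$.

By local character, every realization of $P$ is independent over $A$ from some $b_j$. So the $X_j$ cover $P$. The type $\tp(c/A)$ is the union of boundedly many conjugates of $P$, so it is covered by boundedly many co-analyzable sets. By compactness, some formula in $\tp(c/A)$ is covered by finitely many of them.
\end{proof}

For an element $y$, let $A(y)$ be the set of elements of $\acl^{\eq}(y)$ that are co-analyzable over $\emptyset$. It is invariant as a set under $\Aut(\C/y)$. By Lemma~\ref{coan}(2), it contains every element of $\acl^{\eq}(y)$ that is co-analyzable over $A(y)$. In particular, it is algebraically closed.

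\begin{Lemma}\label{foreign}
Let $A=A(y)$. If $A\subseteq B$ and $y\ind_A B$, then $K\cap\acl(By)\subseteq\acl(B)$.
\end{Lemma}

\begin{proof}
Suppose that $d\in K\cap\acl(by)$ for some tuple $b$ from $B$, but $d\notin\acl(B)$. Then $b\ind_A y$, while $bd$ is not independent from $y$ over $A$. Let $e$ be the canonical base of the Lascar strong type of $bd$ over $Ay$. Since $A\subseteq\acl(y)$, we have
$$e\in\bdd(y)\setminus\bdd(A).$$
Take a Morley sequence $(b_id_i:i<\omega)$ in that type, and write $\bbar$ and $\dbar$ for the sequences of the $b_i$ and the $d_i$. Each $b_i$ is independent from $y$ over $A$, and the $b_i$ are independent over $Ay$. Hence
$$\bbar\ind_A y,\qquad\dbar\subseteq K,\qquad e\in\bdd(\bbar\dbar).$$

The group $\Aut(\C/y)$ preserves $A$ and $K$. So each of the boundedly many conjugates of $e$ over $y$ has a pair of sequences with these three properties. We may replace each pair by another with the same type over $\bdd(y)$, so we may choose the pairs to be independent over $y$. Let $B^*$ be the union of their first components and $K^*\subseteq K$ the union of their second components. Then $B^*\ind_A y$, and every conjugate of $e$ over $y$ lies in $\bdd(B^*K^*)$.

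Take $e^*$ as in Fact~\ref{facts}(4). Then
$$e^*\in\dcl(y),\qquad e\in\bdd(e^*),\qquad e^*\in\bdd(B^*K^*).$$
Since $T$ is small, $e^*$ is interdefinable with a set of imaginaries. Since $e\notin\bdd(A)$, one of these, say $c$, is not in $A$.

Now $c\in\acl(B^*K^*)$, so $c$ is co-analyzable over $B^*$ by Lemma~\ref{coan}(2). Also $c\in\dcl(y)$, so $c\ind_A B^*$. By Lemma~\ref{descend}, $c$ is co-analyzable over $A$. Therefore $c\in A$, a contradiction.
\end{proof}

\begin{Theorem}\label{simple}
Every simple Kueker theory is $\aleph_1$-categorical.
\end{Theorem}

\begin{proof}
By Corollary~\ref{cat}, it suffices to show that the home sort is co-analyzable. Otherwise, by compactness, some element $y$ of the home sort is not co-analyzable over $\emptyset$. Put $A=A(y)$. Then $y\notin A=\acl(A)$.

Apply Corollary~\ref{growK} to the tuple $y$, obtaining a countable model $M$. Although $A$ may be infinite, $M$ contains it, because $A\subseteq\acl^{\eq}(y)$. Choose $y'$ realizing $\tp(y/A)$ with $y'\ind_A M$. Then $y'\notin M$. Also $A(y')=A$, since an automorphism fixing $A$ pointwise maps $y$ to $y'$. By Lemma~\ref{foreign}, $K\cap\acl(My')\subseteq M$. This contradicts the choice of $M$.
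\end{proof}

\end{document}
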